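\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\fin}{{\mathrm{fin}}}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\sgn}{sgn}

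\title{On Root Gaps of Integer Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How small can the distance between two roots of an integer polynomial of degree $d$ and height $H$ be?

Mahler proved in 1964 that it is at least a constant times $H^{-(d-1)}$, and Bugeaud and Dujella found examples with distance $H^{-(2d-1)/3}$. We construct polynomials with distance $H^{-3d/4+O(1)}$, irreducible when $d$ is even. We then prove that Vojta's conjecture rules out anything smaller. The construction is unconditional, and the two results together determine the root separation exponent, under that conjecture, up to an additive constant.

We also deduce from Vojta's conjecture that distinct eigenvalues of an $n\times n$ integer matrix of height $h$ differ by at least $c_nh^{-3n^2/8-O(n)}$, and that the exponents of Mahler and Koksma satisfy $w_n\le w_n^*+(3n+1)/4$.
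\end{abstract}

\section{Introduction}

This paper concerns a classical question:
\begin{quote}
If a polynomial of degree $d$ has integer coefficients of absolute value at most $H$, how small can the distance between two of its roots be?
\end{quote}
For squarefree $f\in\Z[x]$, write $H(f)$ for the largest absolute value of a coefficient and $\sep(f)$ for the least distance between two complex roots. The \emph{root separation exponent} is
$$
e(d)=\limsup_{\deg f=d,\ H(f)\to\infty}\frac{-\log\sep(f)}{\log H(f)}.
$$

Abrams, Landau, Pommersheim and Srivastava \cite{ALPS} brought the theory of eigenvalue gaps of integer matrices to the level of this problem, in which the exponent was known up to a constant factor. Our aim is to identify the factor. We show that for $d\ge6$
\begin{equation}\label{result}
\frac{3d}{4}-\frac94\ \le\ e(d)\ \le\ \frac{3d}{4}+\frac14 .
\end{equation}
The first inequality is unconditional. The second assumes Vojta's generalization of the $abc$ conjecture, which is stated in Section \ref{sec:vojta}.

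\subsection{Background}

Mahler's discriminant inequality \cite{Mahler} gives $e(d)\le d-1$. Equality holds for $d=2$, and for $d=3$ by work of Evertse \cite{Evertse} and Sch\"onhage \cite{Sch}. For larger $d$, Evertse has gained a small power of $\log H$ \cite{EvertseTalk}, but no power of $H$ has been saved.

On the side of examples, the polynomials of Mignotte \cite{Mignotte}, which are the ones used in \cite{ALPS}, have exponent about $d/4$. Bugeaud and Mignotte \cite{BM} reached $d/2$. The best published bounds are those of Bugeaud and Dujella:
$$
\frac d2+\frac{d-2}{4(d-1)}\quad\text{for irreducible polynomials \cite{BD1}},\qquad
\frac{2d-1}{3}\quad\text{for reducible ones \cite{BD2}}.
$$
Sections \ref{sec:curve} and \ref{sec:explicit} raise both leading constants to $3/4$.

\begin{theorem}\label{thm:explicit}
For every even $d\ge6$ there are a constant $C$ and infinitely many irreducible $f\in\Z[x]$ of degree $d$ such that
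$$
\sep(f)\le C\,H(f)^{-\left(\frac{3d}{4}-\frac32+\frac3d\right)} .
$$
\end{theorem}

Multiplying by a linear factor gives the first inequality of \eqref{result} for odd $d$. The exponent in the theorem beats the irreducible bound above for all even $d\ge6$, and the reducible bound for all even $d\ge12$.

Our second theorem shows, conditionally, that this exponent is within $1$ of the truth. We state it in a form that also covers clusters of roots and eigenvalues. Let $[\alpha,\beta]=|\alpha-\beta|/\sqrt{(1+|\alpha|^2)(1+|\beta|^2)}$ be the chordal distance, and put
$$
\Pi(f)=\min_{\alpha}\prod_{\beta\ne\alpha}[\alpha,\beta],\qquad f_R(x)=f(Rx),
$$
where $\alpha$ and $\beta$ run over the roots of $f$. Since $[\alpha,\beta]\le\min(1,|\alpha-\beta|)$, we have $\sep(f)\ge R\,\Pi(f_R)$.

\begin{theorem}\label{thm:sharp}
Assume Vojta's conjecture. Let $d\ge4$ be even and let $\kappa>(3d-2)/4$. There is $c>0$ such that
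$$
\Pi(f_R)\ge c\,\bigl(R^{-d/2}H(f_R)\bigr)^{-\kappa}
$$
for every squarefree $f\in\Z[x]$ of degree $d$ and every integer $R\ge1$. In particular $e(d)\le(3d-2)/4$.
\end{theorem}

The second inequality of \eqref{result} follows, again by adding a linear factor when $d$ is odd.

\subsection{Motivation}

Separation bounds fix the precision that an algorithm needs in order to tell roots or eigenvalues apart. Let $\gap(n,h)$ be the least distance between distinct eigenvalues of an $n\times n$ integer matrix with entries in $[-h,h]$. The lower bound recorded in \cite{ALPS} comes from Mahler's inequality and has order $h^{-n(n-1)}$ for fixed $n$. A direct use of the discriminant gives about $h^{-n^2/2}$. Theorem \ref{thm:sharp} goes past what the discriminant can give.

\begin{corollary}\label{cor:matrix}
Assume Vojta's conjecture. For each $n\ge3$ there is $c_n>0$ such that $\gap(n,h)\ge c_nh^{-(n+1)(3n+1)/8}$ for all $h\ge1$.
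\end{corollary}

Close roots also govern the difference between two classical measures of approximation. For real transcendental $\xi$, Mahler's exponent $w_n(\xi)$ is the supremum of the $w$ such that $|f(\xi)|\le H(f)^{-w}$ for infinitely many $f\in\Z[x]$ of degree at most $n$. Koksma's exponent $w_n^*(\xi)$ is defined in the same way by $|\xi-\alpha|\le H(\alpha)^{-w-1}$, with $\alpha$ algebraic of degree at most $n$. One has $w_n^*\le w_n\le w_n^*+n-1$. The Main Problem of \cite[Section 3.4]{Bugeaud} asks whether all nondecreasing sequences with $n\le w_n^*\le w_n\le w_n^*+n-1$ occur. Under Vojta's conjecture the answer is no, already for $n=4$.

\begin{corollary}\label{cor:koksma}
Assume Vojta's conjecture. For all $n\ge3$ and all real transcendental $\xi$,
$$
w_n(\xi)\le w_n^*(\xi)+\frac{3n+1}{4}.
$$
For even $n$ the last term can be replaced by $(3n-2)/4$.
\end{corollary}

\subsection{Approach}

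The polynomials of Theorem \ref{thm:explicit} are line sections of a single plane curve. We take a conic tangent to the three coordinate lines and pull it back by a monomial map. Persson \cite{Persson} did this with power maps to obtain curves with many singular points. We use the monomials of the Klein--Hurwitz curves instead, which concentrates the singularities in three very deep cusps. Twisting by a cyclic cubic field makes the cusps Galois conjugate. Units and continued fractions then produce rational lines that pass extremely close to one cusp. The continued fraction step is the one used by Evertse and Sch\"onhage for cubics.

The model for Theorem \ref{thm:sharp} is geometric. Gusein-Zade and Nekhoroshev \cite{GN} used the intersection form of a double cover to show that an $A_k$ singularity on a plane curve of degree $d$ has $k\le(3/4+o(1))d^2$. Bounds of this kind also follow from the Kodaira--Spencer map of the family of curves $y^2=f(x)$, as in Arakelov's inequality. That argument differentiates the coefficients of $f$, which makes no sense for integers.

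We therefore take a whole sequence of counterexamples and differentiate along its Zariski closure $X$. The sequence turns the function field of $X$ into a field with a product formula. In Section \ref{sec:vojta} we show that, under Vojta's conjecture, no tensor differential on $X$ has more zeros than poles. This step adapts the foliation argument of Campana and P\u aun \cite{CP}, and its conclusion is in the spirit of McQuillan's tautological inequality and Vojta's tautological conjecture \cite{VojtaCIME}. Sections \ref{sec:pairing} and \ref{sec:sharp} build such a tensor from the roots of $f$ and count its zeros and poles.

\section{A Plane Curve}\label{sec:curve}

Fix $N\ge2$ and let $d=2N+2$. Implied constants in this section and the next may depend on $N$. Put
$$
\lambda(a,b,c)=a^2+b^2+c^2-2ab-2bc-2ca=(b-a-c)^2-4ac
$$
and
$$
\Lambda(u_0,u_1,u_2)=\lambda\bigl(u_0^Nu_1,\ u_1^Nu_2,\ u_2^Nu_0\bigr).
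$$
The form $\Lambda$ has degree $d$ and is invariant under cyclic permutation of its variables. In the chart around $(0:1:0)$ it reads
\begin{equation}\label{chart}
\Lambda(s,1,z)=(z-s^N-sz^N)^2-4s^{N+1}z^N .
\end{equation}

\begin{lemma}\label{lem:irr}
The form $\Lambda$ is irreducible over $\C$.
\end{lemma}

\begin{proof}
On the torus $u_0u_1u_2\neq0$ of $\PP^2$, the monomial map above is an isogeny of degree $N^2-N+1$. The conic $\lambda=0$ is smooth, so the curve $\Lambda=0$ is smooth there. Since $\Lambda(u_0,u_1,0)=u_0^{2N}u_1^2$, the only other points of the curve are the three vertices.

At $(0:1:0)$ use the local coordinates $s$ and $y=z-s^N-sz^N$. Then $z=(y+s^N)/(1-sz^{N-1})$. Give $s$ weight $2$ and $y$ weight $N^2+N+1$. The part of \eqref{chart} of lowest weight is $y^2-4s^{N^2+N+1}$, which is irreducible because $N^2+N+1$ is odd. So the curve is reduced and has one branch at each of its points. Two components would have to meet, so there is only one.
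\end{proof}

\begin{lemma}\label{lem:close}
Let $\eta$ range over a bounded set and let $\delta\ne0$ be small. Then the polynomial $z\mapsto\Lambda(\delta+\eta z,1,z)$ has two zeros, counted with multiplicity, at distance $O\bigl(|\delta|^{(N^2+N+1)/2}\bigr)$ from each other.
\end{lemma}

\begin{proof}
Put $z=\delta^N\zeta$ with $|\zeta|\le3$. As $N\ge2$, we have $s=\delta+\eta z=\delta(1+O(\delta))$. By \eqref{chart},
$$
\delta^{-2N}\Lambda(s,1,z)=A(\zeta)^2-\delta^{N^2-N+1}W(\zeta),
$$
where $A$ and $W$ are polynomials with $A(\zeta)=\zeta-1+O(\delta)$ and $W(\zeta)=O(1)$. So $A$ has a simple zero $\zeta_0=1+O(\delta)$, and $|A(\zeta)|\ge|\zeta-\zeta_0|/2$ for $|\zeta|\le 2$. On the circle $|\zeta-\zeta_0|=C|\delta|^{(N^2-N+1)/2}$, with $C$ a large constant, the first term dominates the second. Rouch\'e's theorem gives two zeros inside the circle. Multiplying by $\delta^N$ gives the claim.
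\end{proof}

\section{Polynomials with gap $H^{-3d/4+O(1)}$}\label{sec:explicit}

We now prove Theorem \ref{thm:explicit}. Let $K=\Q(\cos(2\pi/7))\subset\mathbb R$, a cyclic cubic field, and let $\sigma$ generate its Galois group. For a linear form $\psi(x,y)$ over $\cO_K$, put $\psi_i=\sigma^i\psi$ and
$$
F_\psi=\Lambda(\psi_0,\psi_1,\psi_2).
$$
By cyclic symmetry, $F_\psi\in\Z[x,y]$. With indices modulo $3$, the determinants $c_i(\psi)=\det(\psi_{i+1},\psi_{i+2})$ satisfy
\begin{equation}\label{line}
c_0\psi_0+c_1\psi_1+c_2\psi_2=0 .
\end{equation}

\paragraph{A starting form.}
The six coordinates of $\psi$ in an integral basis differ from the six coefficients of $\psi_0,\psi_1,\psi_2$ by an invertible linear substitution. Thus the generic $F_\psi$ is the restriction of $\Lambda$ to a generic parametrized line. The generic line section of an irreducible complex plane curve has the full symmetric group as its monodromy group \cite[Chapter III, \S1]{ACGH}. By Lemma \ref{lem:irr} and Hilbert's irreducibility theorem, some $F_\psi$ has degree $d$ and Galois group $S_d$. By Chebotarev's theorem it is irreducible modulo some prime $p$.

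Fix such $\psi$ and $p$. From now on constants may depend on them. If two of the $\psi_i$ were proportional, all three would be, and $F_\psi$ would be a power of a linear form up to a scalar. Hence each $c_i(\psi)$ is nonzero and the zero $\xi$ of $\psi_1(x,1)$ is irrational.

\paragraph{Moving the line.}
Let $a'/q'$ and $a/q$ be consecutive convergents of $\xi$, with $q'<q$, and let
$$
U=\begin{pmatrix}a&a'\\ q&q'\end{pmatrix}\in \mathrm{GL}_2(\Z).
$$
Both $|q\xi-a|$ and $|q'\xi-a'|$ are less than $1/q$. So $\psi_1\circ U$ has coefficients $O(1/q)$, while $\psi_0\circ U$ and $\psi_2\circ U$ have coefficients $O(q)$.

Put $B=q^{1/3}$. The units congruent to $1$ modulo $p$ have finite index in $\cO_K^\times$. By Dirichlet's unit theorem, one of them satisfies
$$
|\varepsilon|\asymp B^{-2},\qquad|\sigma\varepsilon|\asymp B^{4},\qquad|\sigma^2\varepsilon|\asymp B^{-2}.
$$
Let $\varphi=\varepsilon\cdot(\psi\circ U)$. All coefficients of $\varphi_0,\varphi_1,\varphi_2$ are $O(B)$, so those of $F_\varphi$ are $O(B^d)$. Also $F_\varphi\equiv F_\psi\circ U\pmod p$, so $F_\varphi$ is irreducible. Since $U$ changes determinants only by a sign,
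$$
|c_0(\varphi)|\asymp B^2,\qquad|c_1(\varphi)|\asymp B^{-4},\qquad|c_2(\varphi)|\asymp B^2 .
$$

\paragraph{The close roots.}
Put $z=\varphi_2/\varphi_1$ and $s=\varphi_0/\varphi_1$. By \eqref{line},
$$
s=\delta+\eta z,\qquad |\delta|=|c_1/c_0|\asymp B^{-6},\qquad |\eta|=|c_2/c_0|\asymp1 ,
$$
and $F_\varphi=\varphi_1^d\,\Lambda(s,1,z)$. The M\"obius map $(x:y)\mapsto z$ has entries $O(B)$ and determinant $\pm c_0(\varphi)$, which has size $B^2$. It therefore changes chordal distances by a bounded factor.

By Lemma \ref{lem:close}, $F_\varphi$ has two zeros in $\PP^1(\C)$ at chordal distance $O(B^{-3(N^2+N+1)})$. They are distinct because $F_\varphi$ is irreducible. In one of the two standard charts both have absolute value at most $2$. Thus one of $f=F_\varphi(x,1)$ and $f=F_\varphi(1,x)$ is irreducible of degree $d$ and satisfies
$$
H(f)\ll B^d,\qquad\sep(f)\ll B^{-3(N^2+N+1)} .
$$
Finally $3(N^2+N+1)/d=3d/4-3/2+3/d$. Letting $q\to\infty$ proves Theorem \ref{thm:explicit}. \qed

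\section{A Consequence of Vojta's Conjecture}\label{sec:vojta}

We use the following case of the conjecture in \cite{Vojta}. Here $h$ is a logarithmic Weil height, and $N^{(1)}(D,P)$ is the sum of $\log p$ over the primes $p$ at which $P$ meets $D$ on a fixed integral model. For $\PP^1$ and $D=\{0,1,\infty\}$ it is the $abc$ conjecture.

\begin{conjecture*}[Vojta]
Let $Y$ be a smooth projective variety over $\Q$, let $D$ be a simple normal crossings divisor and $A$ an ample divisor on $Y$, and let $\epsilon>0$. For all $P\in Y(\Q)$ outside a proper Zariski closed subset,
$$
h_{K_Y+D}(P)\le N^{(1)}(D,P)+\epsilon h_A(P)+O(1).
$$
\end{conjecture*}

\subsection{Places attached to a sequence of points}

Let $X$ be a smooth projective geometrically irreducible variety over $\Q$, with function field $k$ and a simple normal crossings divisor $D$. Let $P_m\in X(\Q)$ be a \emph{generic} sequence, meaning that every proper closed subset contains only finitely many of its terms. Let $L_m\to\infty$, and suppose that $h_A(P_m)=O(L_m)$ for an ample $A$. We take all limits along a fixed nonprincipal ultrafilter.

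For a divisor $G$ with archimedean Weil function $\lambda_G$, define
$$
\gamma(G)=\lim\frac{h_G(P_m)}{L_m},\qquad\gamma_\infty(G)=\lim\frac{\lambda_G(P_m)}{L_m},\qquad\gamma_\fin=\gamma-\gamma_\infty .
$$
These three functions are additive, and they are nonnegative on effective divisors. They are defined on every smooth projective birational model of $X$, compatibly with pullback.

If $G$ is numerically trivial, then $A+jG$ is ample for every $j\in\Z$, which forces $\gamma(G)=0$. The same definition applies to divisors over $\overline\Q$. So $\gamma$ is a Galois invariant numerical class of curves that is nonnegative on effective divisors, that is, a \emph{movable class}.

We attach \emph{places} $v$ with weights $w_v\ge0$ to the prime divisors $G$ of $X$:
\begin{itemize}
\item if $G\not\subset D$, one \emph{finite} place, of weight $\gamma(G)$;
\item if $G\subset D$, a \emph{finite} place of weight $\gamma_\fin(G)$ and an \emph{infinite} place of weight $\gamma_\infty(G)$.
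\end{itemize}
In every case the valuation, also written $v$, is $\ord_G$. We write $\cO_v$ for its ring and $t$ for a local equation of $G$. Since $\gamma$ vanishes on principal divisors, we have the product formula $\sum_vw_v\,v(a)=0$ for $a\in k^\times$.

A \emph{bundle} is a finite-dimensional $k$-vector space $E$ with an $\cO_v$-lattice $E_v$ for each place, all but finitely many of them spanned by one fixed basis. Subspaces, quotients, duals and tensor products inherit lattices. For $e\neq0$ let $\ord_v(e)$ be the largest $j$ with $e\in t^jE_v$. The degree of $E$ is $\sum_vw_v\ord_v(e)$, for any nonzero $e\in\det E$, and the slope is $\deg E/\dim E$. Let $\mu_{\max}$ be the largest slope of a nonzero subspace and $\mu_{\min}$ the smallest slope of a nonzero quotient.

These are adelic vector bundles, in the sense of Chen and Moriwaki, over a field of characteristic zero whose absolute values are all non-archimedean. We use two results of \cite{CM} (Chapters 4 and 5 of the arXiv version). Every bundle has a Harder--Narasimhan filtration, and
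\begin{equation}\label{tensor}
\mu_{\min}(E\otimes E')\ge\mu_{\min}(E)+\mu_{\min}(E').
\end{equation}
As usual, $\mu_{\max}(E^*)=-\mu_{\min}(E)$, and a linear map $E\to E'$ that respects the lattices is zero if $\mu_{\min}(E)>\mu_{\max}(E')$.

We make $\Omega=\Omega^1_{k/\Q}$ into a bundle as follows. The lattice $\Omega_v$ is the stalk of $\Omega^1_X$ at a finite place, and the stalk of $\Omega^1_X(\log D)$ at an infinite place. Let $T$ be the dual bundle.

\subsection{Zeros and poles of tensors}

\begin{proposition}\label{prop:tensor}
Assume Vojta's conjecture. Every nonzero $\Theta\in\Omega^{\otimes j}$ satisfies $\sum_vw_v\ord_v(\Theta)\le0$.
\end{proposition}

\begin{proof}
By \eqref{tensor} and duality it is enough to show that $\mu_{\min}(T)\ge0$. Let $\cF\subset T$ be the step of the Harder--Narasimhan filtration that contains exactly the positive slopes. We may assume $\cF\ne T$. Let $\cN\subset\Omega$ be the annihilator of $\cF$. All slopes of $T/\cF$ are at most $0$, and $\deg(T/\cF)=-\deg\cN$. So it suffices to prove that $\deg\cN\le0$.

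\emph{Step 1: $\cN$ comes from a fibration.} Suppose $\cF\neq0$. Each lattice $T_v$ is closed under the Lie bracket. The bracket therefore induces a $k$-linear map $\cF\otimes\cF\to T/\cF$ that respects lattices. By \eqref{tensor} this map is zero, so $\cF$ defines a foliation on $X$.

Replacing each $T_v$ by the possibly larger stalk of $T_X$ can only increase the degree of a quotient of $\cF$. Hence the foliation, viewed as a saturated subsheaf of $T_X$, has positive minimal slope with respect to $\gamma$. This remains true over $\C$, because the Harder--Narasimhan filtration for a Galois invariant class is defined over $\Q$. By \cite[Theorem 1.1]{CP}, a foliation on a projective manifold whose minimal slope for some movable class is positive has algebraic leaves.

The first integrals of $\cF$ are the solutions of linear equations defined over $\Q$. So there is a dominant rational map $\phi\colon X\dashrightarrow Y$ over $\Q$ such that $\cN$ is spanned by the forms pulled back from $Y$. If $\cF=0$, the identity map has this property. Put $b=\dim Y=\dim\cN$.

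\emph{Step 2: a good model.} We apply the toroidalization theorem \cite[Theorem 1.1]{ADK}. After a birational change of $Y$, it gives a birational morphism $\pi\colon X'\to X$ and a toroidal morphism $\phi\colon(X',D')\to(Y,D_Y)$ of smooth projective simple normal crossings pairs over $\Q$, with $\pi^{-1}(D)\subset D'$. Since $\phi$ is locally monomial and dominant, $\phi^*\Omega^1_Y(\log D_Y)$ is a subbundle of $\Omega^1_{X'}(\log D')$. Thus
$$
\cM=\phi^*\cO(K_Y+D_Y)
$$
is the saturated line subbundle of $\Omega^b_{X'}(\log D')$ with generic fibre $\det\cN$.

Let $G'$ be the reduced divisor underlying $\phi^*D_Y$. Apart from finitely many primes, if $\phi(P)$ meets $D_Y$ at $p$ then $P$ meets $G'$ at $p$. The sequence $\phi(P_m)$ is generic in $Y$ and has height $O(L_m)$. Vojta's conjecture on $Y$, with $\epsilon\to0$, therefore gives
\begin{equation}\label{usevojta}
\gamma(\cM)\le\gamma_\fin(G').
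\end{equation}

\emph{Step 3: comparison.} Let $\cL\subset\Omega^b_X$ be the saturated line subsheaf with generic fibre $\det\cN$. Its saturation in $\Omega^b_X(\log D)$ is $\cL(D_1)$ for a reduced divisor $D_1\le D$. By the definition of the lattices,
$$
\deg\cN=\gamma(\cL)+\gamma_\infty(D_1).
$$
Logarithmic forms pull back to logarithmic forms, so $\pi^*\cL(D_1)$ maps into $\cM$. Hence $\cM=\pi^*\cL\otimes\cO(Z)$ for a divisor $Z\ge\pi^*D_1$.

We claim that also $Z\ge G'$. At the generic point of a component of $G'$, the subbundle $\phi^*\Omega^1_Y(\log D_Y)$ contains a form with nonzero residue, namely $d\log$ of a local equation of $\phi^*D_Y$. So a generator of $\cM$ has a true pole there, whereas the sections of $\pi^*\cL$ are regular forms. This proves the claim. Now \eqref{usevojta} gives
$$
\deg\cN=\gamma(\cM)-\gamma_\fin(Z)-\gamma_\infty(Z)+\gamma_\infty(D_1)\le\gamma(\cM)-\gamma_\fin(G')\le0.\qedhere
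$$
\end{proof}

\section{A Pairing Defined by the Roots}\label{sec:pairing}

Nothing in this section is conditional. Keep the notation of Section \ref{sec:vojta}, and write $d=2g+2$ with $g\ge1$. Let $f\in k[x]$ be squarefree of degree $d$, with roots $\alpha_1,\dots,\alpha_d$ in a splitting field $k'$. Let $\cP$ be the space of polynomials over $k$ of degree less than $g$, which we also regard as binary forms of degree $g-1$. Define a symmetric pairing $\cP\times\cP\to\Omega$ by
$$
\theta_f(a,b)=\sum_{i=1}^d\frac{a(\alpha_i)\,b(\alpha_i)}{f'(\alpha_i)}\,d\alpha_i .
$$
At the points of $X(\C)$ where $f$ specializes to a squarefree polynomial of degree $d$, we also consider
$$
I_f(a,b)=\int_\C\frac{|a(x)b(x)|}{|f(x)|}\,d\mathrm{Area}(x).
$$
For $c,R\in k^\times$ we have
\begin{equation}\label{covariance}
\theta_{cf}=c^{-1}\theta_f,\qquad\theta_f(a,b)=R^2\,\theta_{f_R}(a_R,b_R).
\end{equation}
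In the second identity the term containing $dR$ drops out, because $\sum_iu(\alpha_i)/f'(\alpha_i)=0$ when $\deg u\le d-2$. The integral $I_f$ obeys the same rules with $|c|$ and $|R|$ in place of $c$ and $R$. Both $\theta_f$ and $I_f$ are unchanged when a substitution in $\mathrm{SL}_2(\Z)$ is applied to the binary forms $f,a,b$.

\subsection{The kernel}

Let $\cK=\{a\in\cP:\theta_f(a,\cP)=0\}$. Contracting $\theta_f$ with $\tau\in T$ gives a scalar pairing $\theta_\tau$.

\begin{lemma}\label{lem:hankel}
\begin{enumerate}
\item[(a)] If $\cK\ne0$, then some $\theta_\tau$ has kernel exactly $\cK$.
\item[(b)] If $\cK=0$, then there are $\tau_i\in T$ and integers $0\le j_i\le i$, for $0\le i<g$, such that the functionals $\theta_{\tau_i}(\,\cdot\,,x^{j_i})$ on $\cP$ are linearly independent.
\end{enumerate}
\end{lemma}

\begin{proof}
The value $\theta_\tau(a,b)$ is a linear functional of the product $ab$. We use Sylvester's theorem \cite[Section 1.3]{IK}. Given a nonzero functional on binary forms of degree $n$, the forms all of whose multiples of degree $n$ are annihilated make up an ideal with two coprime generators, of degrees $\rho\le\rho'$ with $\rho+\rho'=n+2$. For the functional attached to $\tau$, write $q_\tau$ for the generator of degree $\rho$. Put $q_\tau=1$ if the functional is zero.

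(a) Take $n=2g-2$. Then $\rho'\ge g$, so the kernel of $\theta_\tau$ consists of the multiples of $q_\tau$ in $\cP$. Hence $\cK$ consists of the multiples of $Q=\operatorname{lcm}_\tau q_\tau$, and $\deg Q<g$. For each of the finitely many proper divisors $Q'$ of $Q$, the $\tau$ with $q_\tau\mid Q'$ form a proper subspace of $T$. Any $\tau$ outside these subspaces has the required kernel.

(b) The choices can be made one at a time, provided that for each $1\le r\le g$ the functionals $\theta_\tau(\,\cdot\,,x^j)$ with $\tau\in T$ and $j<r$ span a space of dimension at least $r$. Suppose this fails for some $r$. Their common kernel $A$ then has dimension greater than $g-r$.

Take $n=g+r-2$. For each $\tau$, the part of degree $g-1$ of the ideal contains $A$. If $\rho'\le g$, that part would have dimension $(g-\rho)+(g-\rho')=g-r$. So $\rho'>g$, and that part consists of the multiples of $q_\tau$. Therefore $A$ consists of the multiples of $Q=\operatorname{lcm}_\tau q_\tau$, and $\deg Q<r$. Every functional annihilates $Qb$ for $\deg b\le n-\deg Q$, and $n-\deg Q\ge g-1$. Thus $Q(x,1)$ is a nonzero element of $\cK$, a contradiction.
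\end{proof}

\subsection{The poles}

Fix a place $v$, attached to the divisor $G$. Extend $v$ to $k'$, with valuation ring $\cO'$. The \emph{colength} of an inclusion of lattices is the valuation of its determinant. Let $F\in\cO_v[x]$ be primitive and squarefree of degree $d$, with roots in $k'$. Put
$$
\Delta=v(\disc F),\qquad s=\max_\alpha\sum_{\beta\ne\alpha}\bigl(v(\alpha-\beta)-\min(0,v(\alpha))-\min(0,v(\beta))\bigr),
$$
where $\alpha,\beta$ run over the roots of $F$. Thus $s$ is the analogue of $-\log\Pi$. Let $\cP_0$ be the lattice of polynomials over $\cO'$ of degree less than $g$.

\begin{lemma}\label{lem:local}
There is a lattice $E\subset\cP_0$, of colength at most $\Delta$ if $v$ is finite and at most $\Delta-2s$ if $v$ is infinite, such that for $a\in E$ and $b\in\cP_0$:
\begin{enumerate}
\item[(i)] $\theta_F(a,b)\in\cO'\otimes\Omega_v$;
\item[(ii)] $I_F(a,b)=O(\log(1/|t|))$ near a general complex point of $G$.
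\end{enumerate}
\end{lemma}

In (ii), elements of $\cO'$ are read as functions on the normalization of $X$ in $k'$, near a general point of the chosen divisor above $G$.

\begin{proof}
After a substitution in $\mathrm{SL}_2(\Z)$, the leading coefficient of $F$ is a unit and its roots $\alpha_i$ lie in $\cO'$. The formula for $\theta_F(a,b)$ makes sense for all $a$ of degree less than $d$. We construct a lattice $E^+$ in $\cO'[x]_{<d}$ with the stated colength and property (i), and put $E=E^+\cap\cP_0$. Intersecting does not increase the colength.

Let $v$ be finite. Take for $E^+$ the set of remainders of $F'u$ modulo $F$, for $u\in\cO'[x]$. Its colength is $v(\operatorname{Res}(F,F'))=\Delta$. For such a remainder $a$,
$$
\theta_F(a,b)=\sum_i(ub)(\alpha_i)\,d\alpha_i .
$$
This is an $\cO'$-linear combination of differentials of power sums of the $\alpha_i$. The power sums lie in $\cO_v$, so (i) holds.

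Let $v$ be infinite. Number the roots so that $s=\sum_{j\ge2}v(\alpha_1-\alpha_j)$. Take for $E^+$ the span of
$$
\frac{F}{x-\alpha_1}\qquad\text{and}\qquad\frac{F}{(x-\alpha_1)(x-\alpha_j)}\quad(2\le j\le d).
$$
The polynomials $F/(x-\alpha_j)$ span a lattice of colength $\Delta/2$, by Vandermonde's determinant. Partial fractions then show that $E^+$ has colength $\Delta/2-s$. This number is nonnegative, so it is at most $\Delta-2s$. Pairing the generators with $b$ gives $b(\alpha_1)\,d\alpha_1$ and
$$
b(\alpha_1)\,d\log(\alpha_1-\alpha_j)+\frac{b(\alpha_1)-b(\alpha_j)}{\alpha_1-\alpha_j}\,d\alpha_j .
$$
Ramification is tame in characteristic zero, so $d\log z\in\cO'\otimes\Omega_v$ for every nonzero $z\in k'$. In particular $d\alpha_j$ lies there too, and (i) follows.

In both cases $a/F$ is a combination, with bounded coefficients, of fractions $1/(x-\alpha_i)$ and $1/((x-\alpha_1)(x-\alpha_j))$. Over a fixed large disc their absolute values have integrals $O(1)$ and $O(1+|\log|\alpha_1-\alpha_j||)$ respectively. Outside the disc $|ab/F|\ll|x|^{-4}$. This proves (ii).
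\end{proof}

\section{The constant $3/4$ is conditionally sharp}\label{sec:sharp}

We prove Theorem \ref{thm:sharp} by contradiction. Suppose that it fails for some $d=2g+2$ and some $\kappa>(3d-2)/4$.

\subsection{The variety of counterexamples}

There are primitive polynomials $f_m$ and integers $R_m\ge1$ such that, with $\tilde f_m(x)=f_m(R_mx)$,
\begin{equation}\label{counter}
-\log\Pi(\tilde f_m)\ge\kappa L_m+m,\qquad\text{where }L_m=\log\bigl(R_m^{-d/2}H(\tilde f_m)\bigr).
\end{equation}
Since $H(\tilde f_m)\ge R_m^d$, the numbers $\log R_m$, $\log H(\tilde f_m)$ and $\log H(f_m)$ are all $O(L_m)$. Only finitely many pairs have bounded $L_m$, so $L_m\to\infty$.

Choose a minimal closed subset $V\subset\PP^d\times\PP^d\times\PP^1$ containing infinitely many of the points $(f_m,\tilde f_m,R_m)$, and discard the other terms. The remaining sequence is generic in $V$, and $V$ is geometrically irreducible. Choose a resolution $X\to V$ with a simple normal crossings divisor $D$ that contains the zeros and poles of the last coordinate $R$ and the pullbacks of both discriminant hypersurfaces. All but finitely many terms lift to points $P_m\in X(\Q)$. The pullback of $\cO(1,1,1)$ is big, so $h_A(P_m)=O(L_m)$. We are thus in the setting of Section \ref{sec:vojta}.

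Let $f\in k[x]$ represent the first coordinate, so that $f_R$ represents the second. Put $R_v=1$ at finite places and $R_v=R$ at infinite places. Write
$$
f(R_vx)=c_vF_v(x),\qquad F_v\in\cO_v[x]\text{ primitive}.
$$
Let $\Delta_v$ and $s_v$ be the invariants of $F_v$ from Section \ref{sec:pairing}. Put $\ell_v=\Delta_v$ at finite places and $\ell_v=\Delta_v-2s_v$ at infinite places.

We record four global relations. With $r=\lim\log R_m/L_m\ge0$, they are
\begin{equation}\label{sums}
\sum_vw_v\,v(R_v)=-r,\qquad\sum_vw_v\,v(c_v)=-1-\frac{dr}{2},\qquad\sum_vw_v\Delta_v=2d-2,
\end{equation}
and
\begin{equation}\label{proximity}
\sum_{v\text{ infinite}}w_vs_v\ge\kappa .
\end{equation}

The first holds because $-\log|R|$ is a Weil function for the divisor of $R$.

For the second, let $C$ and $\tilde C$ be the content divisors of $f$ and $f_R$. They agree outside $D$, so the sum equals $\gamma(C)+\gamma_\infty(\tilde C-C)$. The divisor $-C$ is in the hyperplane class of the first factor, whence $\gamma(C)=-\lim\log H(f_m)/L_m$. Both projections to $\PP^d$ are morphisms on $X$, so $\log H(f_m)-\log H(\tilde f_m)$ is the value at $P_m$ of a Weil function for $\tilde C-C$. The sum is therefore $-\lim\log H(\tilde f_m)/L_m=-1-dr/2$.

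The third follows from the first two, the product formula, and the identity $\disc F_v=c_v^{2-2d}R_v^{d(d-1)}\disc f$.

For \eqref{proximity}, let $S=\sum s_vG_v$, summed over the infinite places, where $G_v$ is the divisor of $v$. Choose an integer $e\geq1$ with $eS$ integral. Zariski locally on $X$, a rescaling and a substitution in $\mathrm{SL}_2(\Z)$ turn $f_R$ into a monic polynomial $F$ with regular coefficients. Let $z$ be a local equation of $eS$. For each root $\alpha$ of $F$, the element $z/F'(\alpha)^e$ is integral at every prime divisor. The elementary symmetric functions of these $d$ elements are thus regular, and so the elements are locally bounded. By compactness of $X(\C)$,
$$
-\log\Pi(\tilde f_m)\le\lambda_S(P_m)+O(1).
$$
Together with \eqref{counter} this gives \eqref{proximity}.

\subsection{The main inequality}

We will show that
\begin{equation}\label{main}
\sum_vw_v\ell_v\ge g .
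\end{equation}
By \eqref{sums} and \eqref{proximity} the left side is at most $2d-2-2\kappa$. So \eqref{main} gives $\kappa\le(2d-2-g)/2=(3d-2)/4$, the desired contradiction.

Make $\cP$ a bundle, with $\cP_v$ spanned by the powers $(x/R_v)^i$ for $i<g$. Put $\nu_v=v(c_v)-2v(R_v)$ and $\nu=-\sum_vw_v\nu_v$. By \eqref{sums}, $\nu=1+(g-1)r$ and $\deg\cP=-rg(g-1)/2$. Hence
\begin{equation}\label{total}
g\nu+2\deg\cP=g .
\end{equation}
In local statements we extend all lattices to $\cO'$ without changing notation. Lemma \ref{lem:local} and \eqref{covariance} give lattices $E_v\subset\cP_v$ of colength at most $\ell_v$ such that, for $a\in E_v$ and $b\in\cP_v$,
\begin{equation}\label{localbounds}
\ord_v\theta_f(a,b)\ge-\nu_v,\qquad I_f(a,b)\ll|t|^{-\nu_v}\log(1/|t|).
\end{equation}

\subsection*{The case $\cK=0$.}

With the integers $j_i$ of Lemma \ref{lem:hankel}(b), form the tensor
$$
\Theta=\sum_{\sigma}\sgn(\sigma)\ \theta_f(x^{\sigma(0)},x^{j_0})\otimes\cdots\otimes\theta_f(x^{\sigma(g-1)},x^{j_{g-1}}),
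$$
where $\sigma$ runs over the permutations of $\{0,\dots,g-1\}$. Its value on $\tau_0\otimes\cdots\otimes\tau_{g-1}$ is a nonzero determinant, so $\Theta\ne0$. The expression is alternating in the first arguments $1,x,\dots,x^{g-1}$. Rewriting them in a basis of $E_v$ and using \eqref{localbounds}, we get
$$
\ord_v\Theta\ge-g\nu_v+v(R_v)\sum_{i<g}(i+j_i)-\ell_v .
$$
Now apply Proposition \ref{prop:tensor}. Since $r\ge0$ and $j_i\le i$,
$$
\sum_vw_v\ell_v\ge g\nu-r\sum_{i<g}(i+j_i)\ge g\nu-rg(g-1)=g .
$$

\subsection*{The case $\cK\neq0$.}

Let $j=\dim\cK$. Let $\ell_v'$ be the colength of $E_v\cap\cK$ in $\cK_v$, and let $\ell_v''$ be the colength of the image of $E_v$ in $(\cP/\cK)_v$. Then $\ell_v'+\ell_v''\le\ell_v$. In view of \eqref{total}, it suffices to prove the two inequalities
\begin{align}
(g-j)\nu+2\deg(\cP/\cK)&\le\sum_vw_v\ell_v'',\label{quotient}\\
j\nu+2\deg\cK&\le\sum_vw_v\ell_v'.\label{kernel}
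\end{align}

\paragraph{The quotient.}
If $j=g$ there is nothing to prove. Otherwise take a basis $a_1,\dots,a_{g-j}$ of $\cP/\cK$, and let
$$
\Theta=\det\bigl(\theta_f(a_i,a_l)\bigr)\in\operatorname{Sym}^{g-j}\Omega\subset\Omega^{\otimes(g-j)} .
$$
It is nonzero by Lemma \ref{lem:hankel}(a). Change the rows to a basis of the image of $E_v$, and the columns to a basis of $(\cP/\cK)_v$. Then \eqref{localbounds} gives
$$
\ord_v\Theta\ge-(g-j)\nu_v+2\ord_v(a_1\wedge\dots\wedge a_{g-j})-\ell_v'' .
$$
Proposition \ref{prop:tensor} yields \eqref{quotient}.

\paragraph{The kernel.}
Inequality \eqref{kernel} is a form of the negativity of Kodaira--Spencer kernels, due to Griffiths and Zuo \cite{Zuo}. We include the argument.

Let $b_1,\dots,b_j$ be a basis of $\cK$ and put $u=b_1\wedge\dots\wedge b_j$. Remove from $X$ a divisor containing $D$, so that on the remaining open set $X^\circ$ the polynomial $f$ is regular and squarefree of degree $d$, and the $b_i$ are regular and independent. Over $X^\circ(\C)$ the curves $y^2=f(x)$ form a smooth family of genus $g$. The map $a\mapsto a\,dx/y$ identifies $\cP$ with $H^{1,0}$, and the squared Hodge norm of $a$ is a constant multiple of $I_f(a,a)$.

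Let $\nabla$ be the Gauss--Manin connection. Modulo holomorphic forms,
$$
\nabla\frac{a\,dx}{y}=\sum_i\frac{a\,dx}{2(x-\alpha_i)y}\otimes d\alpha_i .
$$
The $i$th differential has a double pole at the branch point $\alpha_i$ and no other pole. Computing a residue in the coordinate $\sqrt{x-\alpha_i}$ shows that its cup product with $b\,dx/y$ is a fixed nonzero constant times $a(\alpha_i)b(\alpha_i)/f'(\alpha_i)$. So the cup product of $\nabla(a\,dx/y)$ with $b\,dx/y$ is a constant multiple of $\theta_f(a,b)$.

Since $H^{1,0}$ is Lagrangian, the first derivatives of each $b_i\,dx/y$ lie in $H^{1,0}$. Thus $u$ and its first derivatives lie in $\bigwedge^jH^{1,0}$, on which the flat Hermitian form is positive definite. By the Cauchy--Schwarz inequality, $\log\|u\|^2$ is plurisubharmonic on $X^\circ(\C)$.

Next we bound $\|u\|$ near the boundary. At a place $v$, choose a basis $e_1,\dots,e_j$ of $\cK_v$ such that multiples $z_1e_1,\dots,z_je_j$ form a basis of $E_v\cap\cK$. Then $\sum v(z_i)=\ell_v'$. By \eqref{localbounds},
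$$
\|e_i\|^2\ll|t|^{-\nu_v-v(z_i)}\log(1/|t|).
$$
Hadamard's inequality now gives, near a general point of the divisor of $v$,
$$
\|u\|^2\ll|t|^{\beta_v}\log^j(1/|t|),\qquad\beta_v=2\ord_v(u)-j\nu_v-\ell_v' .
$$
We have $\beta_v=0$ for divisors that meet $X^\circ$. For each boundary divisor $G$, with local equation $t_G$, let $\beta_G$ be the largest $\beta_v$ among its one or two places. For $\epsilon>0$, the locally defined functions
$$
\log\|u\|^2-\sum_G(\beta_G-\epsilon)\log|t_G|
$$
are plurisubharmonic off the boundary. They are locally bounded above outside a set of codimension two, so they extend to plurisubharmonic functions across the boundary. Their $dd^c$ glue to a positive current in the class of $-\sum_G(\beta_G-\epsilon)G$, which is therefore pseudoeffective. Apply $\gamma$ and let $\epsilon\to0$:
$$
\sum_vw_v\beta_v\le\sum_G\gamma(G)\beta_G\le0 .
$$
This is \eqref{kernel}. The proof of \eqref{main}, and hence of Theorem \ref{thm:sharp}, is complete. \qed

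\begin{remark}
Vojta's conjecture entered only through \eqref{usevojta}. For a single polynomial over $\C[t]$ one can take $X=\PP^1$, with all weights equal to $1$ and with only an infinite place at $t=\infty$. Then $\Omega$ has degree $-1$, so the conclusion of Proposition \ref{prop:tensor} holds trivially. In that setting the argument gives the exponent $(3d-2)/4$ unconditionally, in line with \cite{GN}.
\end{remark}

\subsection{Proofs of the corollaries}

Let $d$ be the even number in $\{n,n+1\}$. A squarefree polynomial of degree at most $n$ can be \emph{padded} to a squarefree one of degree $d$ by factors $x-c$, with integers $|c|\le n+1$. This changes the height by a bounded factor and does not increase $\sep$ or $\Pi$.

\begin{proof}[Proof of Corollary \ref{cor:matrix}]
Let $f$ be the padded squarefree part of the characteristic polynomial, and let $R=(n+1)h$. Then $f$ is monic and its roots have absolute value at most $R$, so $H(f_R)\le2^dR^d$. Theorem \ref{thm:sharp}, with $\kappa=(3d-2)/4+2/d$, gives
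$$
\sep(f)\ge R\,\Pi(f_R)\gg R^{1-\kappa d/2}=R^{-d(3d-2)/8}.
$$
Since $d\le n+1$, the claim follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:koksma}]
Let $0<w<w_n(\xi)$ and $\kappa>(3d-2)/4$. By Gelfond's lemma on heights of products, there are infinitely many irreducible primitive $f$ of degree at most $n$ with $|f(\xi)|\le H(f)^{-w}$ (see \cite{Bugeaud}). Let $\alpha$ be a root of $f$ nearest to $\xi$. Then $\alpha$ is bounded, and $|\xi-\alpha|\le2^{n-1}|f(\xi)|/|f'(\alpha)|$. Comparing the height with the Mahler measure, and applying Theorem \ref{thm:sharp} to the padded polynomial, gives
$$
|f'(\alpha)|\gg H(f)\,\Pi(f)\gg H(f)^{1-\kappa}.
$$
Thus $|\xi-\alpha|\ll H(\alpha)^{-(w-\kappa)-1}$, and so $w_n^*(\xi)\ge w-\kappa$.
\end{proof}

\section{Questions}

For even $d\ge6$, and under Vojta's conjecture, our two theorems place $e(d)$ in an interval of length $1-3/d$. They do not give its exact value, and they give no unconditional improvement of Mahler's inequality. We end with some problems that the methods above leave open.

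\begin{enumerate}
\item For which even $d$ is $e(d)=(3d-2)/4$?
\item Is the exponent $3d/4-O(1)$ attained by irreducible polynomials of odd degree, or by monic polynomials?
\item What is the exponent for real-rooted polynomials? This is the last question of \cite{ALPS}, and our construction gives no control over the number of real roots.
\item Does the $abc$ conjecture alone imply $e(d)\le(1-c)d$ for some $c>0$ and all large $d$?
\end{enumerate}

\end{document}
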